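\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1 }\nopagebreak}

\begin{document}

\title[Extending to convex cocompact surface groups]{Every pseudo-Anosov lies in a convex cocompact closed surface subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
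For every surface of complexity at least two, we prove that each convex cocompact free subgroup of the mapping class group is contained in a convex cocompact closed surface subgroup. In particular this applies to every pseudo-Anosov, without passing to a power. Consequently every closed fibered hyperbolic three manifold embeds fiberwise in a surface bundle over a closed surface with Gromov hyperbolic fundamental group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The broad context.}
Finite volume hyperbolic three manifolds contain closed quasi-Fuchsian surfaces in great abundance \cite{KM,MZ,BC,CF,KW}. In applications, the freedom to say where such a surface should go matters as much as its existence. Farb and Mosher introduced the analogue of a quasi-Fuchsian group inside a mapping class group, namely a convex cocompact subgroup. They constructed free examples and asked for closed surface groups \cite{FM}. These would act cocompactly on quasi-isometrically embedded hyperbolic planes in the curve graph, which was one motivation for Wright's study of the connectivity of that graph and its boundary \cite{Wright}.

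Here we show that such surface groups can be made to contain any prescribed convex cocompact free group.

\subsection{Main results.}
Let $S=S_{g,p}$ be the connected orientable surface of genus $g$ with $p$ punctures. Throughout, $S$ is \emph{non-exceptional}, meaning $3g-3+p\geq 2$. We write $\Mod(S)$ for its mapping class group and $\cC S$ for its curve graph. A homomorphism from a finitely generated group to $\Mod(S)$ is \emph{convex cocompact} if its orbit maps to $\cC S$ are quasi-isometric embeddings. For subgroups this agrees with the definition of Farb and Mosher \cite{Shadows,Ham}. A convex cocompact homomorphism from a torsion free group is injective.

\begin{theorem}\label{T:main}
Let $T$ be a compact connected orientable surface with non-empty boundary, other than a disc, and let $\rho:\pi_1T\to\Mod(S)$ be convex cocompact. Then $T$ is a subsurface of a closed orientable surface $\Sigma$ such that $\rho$ extends to a convex cocompact homomorphism $\pi_1\Sigma\to\Mod(S)$.
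\end{theorem}

Every non-trivial free group of finite rank is the fundamental group of such a $T$, and a pseudo-Anosov generates a convex cocompact group.

\begin{corollary}\label{C:pA}
Every convex cocompact free subgroup of $\Mod(S)$, and in particular every pseudo-Anosov, is contained in a convex cocompact closed surface subgroup.
\end{corollary}

When $S$ is closed, convex cocompact monodromy makes the fundamental group of an $S$-bundle Gromov hyperbolic \cite{Ham,MS}. Taking $T$ to be an annulus gives the following.

\begin{corollary}
Every closed hyperbolic three manifold fibering over the circle with fiber $S$ is the restriction, to a simple closed curve in the base, of an $S$-bundle over a closed surface whose total space has Gromov hyperbolic fundamental group.
\end{corollary}

We also obtain a periodic and prescribed form of a positive answer to \cite[Question 1.4]{Wright}.

\begin{corollary}
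Every orbit in $\cC S$ of a convex cocompact free group lies within bounded distance of a quasi-isometrically embedded hyperbolic plane on which a subgroup of $\Mod(S)$ acts cocompactly.
\end{corollary}

\subsection{Previous results.}
The closest earlier theorem is that of Kent and Leininger, who found purely pseudo-Anosov closed surface subgroups for closed $S$ of genus at least four \cite{KL}. Their examples come from a representation of the figure-eight knot group, and were counted by Han, Rao, and Wan \cite{HRW}. Both the convex cocompactness of these examples and the question of Farb and Mosher are recorded as open in \cite{DDLRS}. Our construction is independent of \cite{KL}, and its point is that the free group is arbitrary.

Earlier, Leininger and Reid built surface subgroups with a single conjugacy class of maximal reducible cyclic subgroups \cite{LR}. Clay, Leininger, and Mangahas obtained undistorted surface subgroups from right-angled Artin groups and showed that these always contain reducible elements \cite{CLM}. Without a group action, Leininger and Schleimer found hyperbolic planes in certain curve graphs \cite{LS}, and Chaika and Hensel found paths of cobounded laminations \cite{CH}.

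\subsection{Structure of the proof.}
As in \cite{Wright}, the base case is the five times punctured sphere and the basic objects are pentagons. We tile a surface by right-angled polygons, label the lines of the tiling by curves, and twist a large amount about the label when crossing a line. The idea of controlling such a representation by ordering large subsurface projections comes from \cite{CLM}. The difficulty is that a closed line has reducible monodromy.

Two steps remove the closed lines. First we find polygons on which a line can stop. Stopping a line creates twisting on another line, but only half as much, so finitely many pieces suffice. Second, Davis's reflection trick \cite{Davis} gives surfaces with many more places to stop lines than closed lines, and a cut and paste stops all of them.

For general $S$, we attach bands to $T$ until each boundary monodromy is a lift from the five times punctured sphere, and then cap off using the base case. The general position that this requires comes from the local path connectivity of $\partial\cC S$ \cite{Gabai,Wright} and Wright's technique of pushing paths by large Dehn twists.

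\subsection{Open questions.}
Our proof gives no useful bound on the genus of $\Sigma$.

\begin{question}
How does the least genus in Corollary \ref{C:pA} depend on the stretch factor of the pseudo-Anosov?
\end{question}

\begin{question}
Does the analogue of Theorem \ref{T:main} hold for $\mathrm{Out}(F_n)$ acting on the free factor graph?
\end{question}

\section{The Bounded Geodesic Image Theorem and other tools}

\subsection{Projections.}
Subsurfaces are connected, essential, and not pants. Two curves \emph{cross} if they have positive intersection number, and a curve \emph{cuts} a subsurface $Z$ if its projection to $Z$ is non-empty. We write $d_Z(x,y)$ for the diameter of the union of the projections of $x$ and $y$, and $d_a$ when $Z$ is the annulus about $a$. The Dehn twist $\tau_a$ acts on the curve graph of that annulus as translation by $1$ acts on $\bZ$, up to bounded additive error.

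The graph $\cC S$ is Gromov hyperbolic \cite{MMI}, and disjoint curves cutting $Z$ have $d_Z\leq 3$. The first and last parts of the next theorem are from \cite{MMII}, and the second is from \cite{Beh}.

\begin{theorem}\label{T:proj}
There is $M\geq 10$ for which the following hold.
\begin{enumerate}
\item\label{BGI} If $Z$ is a proper subsurface and $d_Z(x,y)>M$, then every geodesic from $x$ to $y$ has a vertex that does not cut $Z$. This also holds in the curve graphs of non-annular subsurfaces, including Farey graphs.
\item\label{Behr} If $\partial Z$ cuts $Z'$, $\partial Z'$ cuts $Z$, and $x$ cuts both, then $d_Z(\partial Z',x)\leq M$ or $d_{Z'}(\partial Z,x)\leq M$.
\item\label{count} For curves or markings $x,y$, only finitely many $Z$ have $d_Z(x,y)>M$. If $x$ is a fixed marking and $y=gx$, their number is at most linear in the word length of $g$.
\end{enumerate}
\end{theorem}

After enlarging $M$, if $\partial Z$ cuts $Z'$ and $x,y$ are markings, then
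\begin{equation}\label{E:behind}
d_{Z'}(x,\partial Z)>d_{Z'}(x,y)+M\quad\Longrightarrow\quad d_Z(x,y)\leq 2M.
\end{equation}
This follows from \eqref{BGI} if $Z\subset Z'$, and from \eqref{Behr} otherwise.

Orbits of a convex cocompact group have uniformly bounded projections to proper subsurfaces \cite{Shadows}. We also use the theorem of Bestvina, Bromberg, Kent, and Leininger that a finitely generated subgroup is convex cocompact if it is undistorted and purely pseudo-Anosov \cite{BBKL}.

\subsection{Sequences of curves on $S_{0,5}$.}
The graph $\cC S_{0,5}$ has no triangles or quadrilaterals, and distinct non-adjacent vertices cross. The neighbours of a curve $a$ are the vertices of the Farey graph $\cF_a$ of the four-holed sphere $W_a$ bounded by $a$. For $x,y$ crossing $a$, set
$$D_a(x,y)=\max\big(d_a(x,y),d_{W_a}(x,y)\big).$$

\begin{lemma}\label{L:sequence}
Let $a_0,\ldots,a_n\in\cC S_{0,5}$, with consecutive curves crossing and $D_{a_j}(a_{j-1},a_{j+1})\geq K\geq 4M$ for $0<j<n$. Then the curves cross pairwise, and $D_{a_j}(a_i,a_k)\geq K-2M$ for $i<j<k$. The same holds with $d_{a_j}$ in place of $D_{a_j}$.
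\end{lemma}

\begin{proof}
This is the usual induction on $k-i$. If $i<j-1$, then $D_{a_{j-1}}(a_i,a_j)>M$, so $D_{a_j}(a_i,a_{j-1})\leq M$ by Theorem \ref{T:proj}\eqref{Behr}. Likewise $D_{a_j}(a_{j+1},a_k)\leq M$ if $k>j+1$. The inequality follows, and it forces $a_i$ to cross $a_k$.
\end{proof}

\subsection{Towers.}\label{SS:towers}
If $\sigma$ is an orientation preserving involution of a surface $R$, we regard the branch points of $R/\sigma$ as punctures. A \emph{tower} from $S$ to $R$ is a possibly empty sequence of such quotients, all non-exceptional, starting at $S$ and ending at $R$.

The mapping classes of $S$ that descend along a given tower form a group which maps to $\Mod(R)$ with finite kernel and finite index image \cite{BH}. Since $\Mod(S)$ is virtually torsion free, a finite index subgroup of $\Mod(R)$ lifts to $\Mod(S)$. By Rafi and Schleimer's theorem for orbifold covers \cite{RS}, lifting curves is a quasi-isometric embedding $\cC R\to\cC S$. We thus view $\partial\cC R$ as a closed subset of $\partial \cC S$.

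\section{General position in the Gromov boundary}

Let $X=\cC S$, with base vertex $o$. Neighbourhoods are taken in $X\cup\partial X$. The \emph{shadow} of a vertex $a$ is the set of $y$ whose Gromov product $(y|a)_o$ is at least $d(o,a)-C_0$, for a fixed $C_0$ that is large compared to the hyperbolicity constant.

We use two elementary facts about a neighbourhood $V$ of a compact set $A\subset\partial X$. First, the shadows of all vertices close enough to $A$ lie in $V$. Second, if $A$ is a path, then any two vertices close enough to its endpoints are joined by an edge path in $V$. For the latter, subdivide $A$ finely, approximate the division points by vertices, and join these by geodesics.

The space $\partial X$ is path connected and locally path connected \cite{Gabai}, \cite[Corollary 1.3]{Wright}. The next lemma improves this. For punctured spheres it also follows from Gabai's locally finite discs property \cite{Gabai2}.

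\begin{lemma}\label{L:Zset}
If $U\subset\partial X$ is open and connected and $\Omega\subset\partial X$ is compact, then $U-\Omega$ is path connected and dense in $U$.
\end{lemma}

\begin{proof}
By Theorem \ref{T:proj}\eqref{BGI}, the projection to the annulus about a curve $a$ extends coarsely to $\partial X$ and is bounded on compact sets. Suppose $E\subset\partial X$ has bounded projection to this annulus. Then for large $N$, the set $\tau_a^NE$ misses $\Omega$ and lies in the shadow of $a$. This proves density.

Given $\xi,\xi'\in U-\Omega$, choose path connected neighbourhoods of them in $U-\Omega$. Choose an edge path $a_0,\ldots,a_r$ whose shadows meet $\partial X$ inside $U$, the first and last inside these two neighbourhoods. Fix $\lambda\in\partial X$, and let $a,b$ be consecutive vertices of the path, in either order. Let $E$ be the $\langle\tau_b\rangle$-orbit of a path from $\lambda$ to $\tau_b\lambda$. The twist $\tau_b$ fixes $a$ and some curve crossing $a$, so $E$ has bounded projection to $a$. Hence $\tau_a^NE$ joins $\tau_a^N\lambda$ to $\tau_a^N\tau_b^N\lambda$ in $U-\Omega$ for large $N$. As $\tau_a$ and $\tau_b$ commute, all the points $\tau_{a_i}^N\lambda$ lie in one path component of $U-\Omega$, and this component contains $\xi$ and $\xi'$.
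\end{proof}

\begin{lemma}\label{L:arcs}
Let $F<\Mod(S)$ be torsion free and convex cocompact, with limit set $\Lambda\subset\partial X$. Suppose $w_1,\ldots,w_l\in F$, and $w_j$ descends along a tower to $R_j$. Then there are paths $A_j\subset\partial\cC R_j$, each joining some point to its image under $w_j$, with neighbourhoods $V_j$ disjoint from $\Lambda$, such that for $g\in F$
$$gV_i\cap V_j\neq\emptyset\quad\Longrightarrow\quad i=j\text{ and }g\in\langle w_j\rangle.$$
\end{lemma}

\begin{proof}
A compact subset of $\partial X-\Lambda$ has a neighbourhood $V$ on which the products $(y|go)_o$, $g\in F$, are bounded. Since $d(o,go)$ is coarsely $(y|go)_o+(g^{-1}y|g^{-1}o)_o$, only finitely many translates of $V$ meet $V$. So $F$ acts properly and freely on $\partial X-\Lambda$, and it suffices to obtain the conclusion for the paths themselves.

Suppose $A_1,\ldots,A_{j-1}$ have been chosen, and let $E$ be the union of their translates. We apply Lemma \ref{L:Zset} to $R_j$ repeatedly. Pick $\lambda_0\notin\Lambda\cup E$ and join it to $w_j\lambda_0$ in $\partial\cC R_j-\Lambda$. Cover this path by a sequence of connected open sets $U_1,\ldots,U_r\subset \partial\cC R_j-\Lambda$. We take these so small that each is disjoint from its non-trivial translates and meets only finitely many translates of any compact subset of $\partial X-\Lambda$. Pick $\lambda_s\in (U_s\cap U_{s+1})-E$ so that $\lambda_0,\ldots,\lambda_{r-1}$ are in distinct $F$-orbits, and set $\lambda_r=w_j\lambda_0$.

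Now successively join $\lambda_{s-1}$ to $\lambda_s$ in $U_s$. At each step avoid $E$, as well as the translates under $F-\langle w_j\rangle$ of all the $\lambda_t$ and of the subpaths already chosen. The endpoints are not in the avoided set, by the earlier choices. The concatenation is $A_j$.
\end{proof}

\section{The key propositions}

We now state two propositions and deduce Theorem \ref{T:main} from them. The first is proved in Sections \ref{S:criterion} and \ref{S:05}, and the second in Section \ref{S:higher}.

\subsection{The five times punctured sphere.}

\begin{proposition}\label{P:05}
Let $w\in\Mod(S_{0,5})$ be pseudo-Anosov, with fixed points $w^\pm$. Let $A$ be a path in $\partial\cC S_{0,5}-\{w^\pm\}$ joining a point to its image under $w$, and let $V$ be a neighbourhood of $A$. Then a power of $w$ lies in a convex cocompact closed orientable surface subgroup whose limit set is contained in $\{w^\pm\}\cup\langle w\rangle V$.
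\end{proposition}

\subsection{Reduction to the five times punctured sphere.}

\begin{proposition}\label{P:higher}
Let $T$ and $\rho$ be as in Theorem \ref{T:main}. Then $\rho$ has a convex cocompact extension to a compact connected orientable surface $T'\supset T$, with $\chi(T')<0$ and $\partial T'\neq\emptyset$, such that:
\begin{enumerate}
\item the monodromy of each boundary component of $T'$ descends along some tower to $S_{0,5}$;
\item\label{cover} for each $n\geq 1$, the inclusion of $T$ lifts to a finite cover of $T'$ in which every boundary component has degree $n$ over its image.
\end{enumerate}
\end{proposition}

\subsection{Capping off.}

\begin{proof}[Proof of Theorem \ref{T:main}]
Take $T'$ from Proposition \ref{P:higher}. Let $F$ be the image of $\pi_1T'$, with limit set $\Lambda$ and boundary monodromies $w_j$, and take $A_j,V_j$ from Lemma \ref{L:arcs}. Apply Proposition \ref{P:05} at the bottom of the $j$th tower, and lift a finite index subgroup to $S$. We get a closed hyperbolic surface $\Sigma_j$ with a convex cocompact representation in $\Mod(S)$, whose limit set lies in $\{w_j^\pm\}\cup\langle w_j\rangle V_j$. It has a closed geodesic $\gamma_j$, possibly non-primitive, with monodromy $w_j^n$. We may take $n$ independent of $j$.

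Let $T''$ be the connected cover given by \eqref{cover}. Give it a hyperbolic metric in which each boundary component over the $j$th one is a geodesic of the same length as $\gamma_j$. Fix a large number $r$. By Scott's separability theorem \cite{Scott}, $\gamma_j$ lifts to a simple closed geodesic with an embedded collar of radius $r$ in some finite cover of $\Sigma_j$. Take two copies of $T''$, oppositely oriented. For each boundary component of $T''$, cut a copy of the appropriate cover along $\gamma_j$, and glue its two boundary circles to this component in the two copies of $T''$. The representations match along the gluing circles. Let $\Sigma$ be the resulting component containing the first copy of $T''$.

Fix equivariant quasi-isometric embeddings of the $\widetilde\Sigma_j$ and of $\widetilde T''$ in $X$ that agree along the glued lines. They do not depend on $r$, and they define an equivariant map $f:\widetilde\Sigma=\bH^2\to X$. They also define a map $f$ on the plane $U$ obtained from either copy of $\widetilde T''$ by attaching a whole half-plane of the appropriate $\widetilde\Sigma_j$ along each boundary line. By the choice of the $V_j$, the open limit arcs of these half-planes are disjoint from each other and from $\Lambda$.

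We claim that $f|_U$ is a quasi-isometric embedding. Let $x$ lie in a half-plane $\Pi$, with nearest point $p\in\partial\Pi$. It is enough to bound $(fx|fy)_{fp}$ uniformly for $y\notin\Pi$. After translating, $\Pi$ is one of finitely many half-planes and $p$ lies in a fixed compact set, so $fx$ can accumulate only on the open limit arc of $\Pi$. Compactness then gives a bound for $y\in\widetilde T''$, and for $y$ in any finite number of the other half-planes. Otherwise $y$ lies in a half-plane whose boundary point $p'$ nearest to $y$ is far from $p$. The broken geodesic $fx,fp,fp',fy$ then has a long middle segment and bounded Gromov products at both breaks, which again gives a bound.

A geodesic segment of length $r$ in $\widetilde\Sigma$ lies in a copy of part of $U$ or of some $\widetilde\Sigma_j$. So $f$ takes geodesics to $r$-local quasi-geodesics with constants independent of $r$. For large $r$ these are uniform quasi-geodesics, since $X$ is hyperbolic.
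\end{proof}

\section{A sufficient condition for convex cocompactness}\label{S:criterion}

In this section and the next, $S=S_{0,5}$.

\subsection{Labelled tilings.}
A \emph{tiled surface} is a compact surface divided by a finite graph into discs and annuli, called tiles, so that each vertex is modelled on a vertex of a tiling of a rectangle by rectangles. An interior vertex is thus either a \emph{crossing}, of valence four, or a T-shaped \emph{stop}. A \emph{line} is a maximal straight edge path. It is closed, or it is a segment ending at stops or on the boundary. The tiles along an interior line form its two \emph{banks}.

A \emph{side} of a tile is a part of its boundary between consecutive corners, and is \emph{long} if it has a stop in its interior. We require that a long side have exactly two edges and that its endpoints not be stops. We also require that disc tiles have at least five sides and that annular tiles have corners on both boundary circles. A \emph{pentagonal} tile is a disc with five sides, none long.

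\begin{definition}
A \emph{labelling} of a tiled surface $Y$ is a homomorphism $\rho:\pi_1Y\to\Mod(S)$ with an equivariant assignment of a curve to each line of $\widetilde Y$, such that for each tile $P$ of $\widetilde Y$:
\begin{enumerate}
\item the sides of $P$ and the lines stopping on its long sides receive distinct curves, called the \emph{labels of $P$};
\item two sides of $P$ have adjacent labels if and only if they are consecutive.
\end{enumerate}
The \emph{twisting} across an interior edge labelled $a$ is the set of numbers $d_a(x,y)$, where $x$ and $y$ cross $a$ and are labels of the two tiles meeting along that edge.
\end{definition}

Equivalently, we have an $S$-bundle over $Y$ with a locally constant curve in the fiber along each line. In this form labelled surfaces can be cut and glued.

\begin{proposition}\label{P:criterion}
For each $B$ there is $L_0$ with the following property. Let $\Sigma$ be a closed connected labelled tiled surface such that:
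\begin{enumerate}
\item\label{H:lines} no line is closed;
\item\label{H:twist} the twisting across every edge is at least $L_0$;
\item\label{H:bound} for each line, with label $a$, the labels of any one tile along it have projection of diameter at most $B$ to $W_a$, and on at least one bank the same is true for the annulus about $a$;
\item\label{H:special} each tile that is not pentagonal either is a disc sharing edges only with pentagonal tiles, or lies in one of a family of disjoint tiled annuli in $\Sigma$ that have pseudo-Anosov monodromy and no long sides. Annular tiles are essential in these annuli.
\end{enumerate}
Then $\rho$ is convex cocompact.
\end{proposition}

For the rest of the section we work in $\widetilde\Sigma$ under these hypotheses, and set $K=B+4M$.

\subsection{Crossing a line.}
Let $H$ be a line with label $a$. Each vertex of $H$ lies on one other line, which we call a \emph{transversal}. Consecutive transversals have distinct labels adjacent to $a$, so these labels cross. If $b,b',b''$ label three consecutive transversals, then $b$ and $b''$ are labels of two tiles sharing an edge labelled $b'$. Hence $d_{b'}(b,b'')\geq L_0$, and Lemma \ref{L:sequence} applies to the transversals.

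\begin{lemma}\label{L:banks}
If $L_0$ is large in terms of $B$, then $D_a(x,y)\geq K$ whenever $x,y$ cross $a$ and are labels of tiles $P,P'$ on opposite banks of $H$.
\end{lemma}

\begin{proof}
We may assume that $P,P'$ share no edge of $H$. Let $b_1,\ldots,b_r$ label the transversals from the last one touching $P$ to the first one touching $P'$. By Lemma \ref{L:sequence} and Theorem \ref{T:proj}\eqref{BGI}, a geodesic from $b_1$ to $b_r$ in $\cF_a$ contains every $b_i$. Thus $d_{W_a}(x,y)\geq r-1-2B$.

Say the bank of $P'$ has the annular bound in \eqref{H:bound}. Consecutive tiles on a bank have a common label crossing $a$, namely that of the line at the far end of their common edge. So $d_a(x,y)\geq L_0-rB$. One of the two bounds is at least $K$.
\end{proof}

\subsection{Chains.}
A \emph{chain} is a sequence $P_0,H_1,P_1,\ldots,H_n,P_n$ in which the tiles $P_{i-1},P_i$ lie on opposite banks of the line $H_i$, and $H_i,H_{i+1}$ contain distinct non-consecutive sides of $P_i$. The tiles $P_{i-1}$ and $P_i$ need not touch.

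\begin{lemma}\label{L:chains}
Any two tiles are joined by a chain.
\end{lemma}

\begin{proof}
Fix $P_0$. Say $P$ is \emph{reached along} $H$ if a chain from $P_0$ ends with $H,P$. In that case every tile on the same bank is reached along $H$. We first note the following.

\begin{itemize}
\item[$(*)$] Suppose $P$ is reached along $H$, and another side $J$ of $P$ runs from $v\in H$ to $u$. If $H$ does not end at $v$, then the tiles across this side are reached. The one at $u$ is reached along its side meeting $J$ in the direction of $v$.
\end{itemize}
Indeed, the tile across $J$ at $v$ is on the same bank of $H$ as $P$. If the side is long, we then extend the chain across the line that stops at its midpoint.

Given a chain of length $n\geq 1$, walk from $Q_0=P_{n-1}$ in either direction along its bank of $H_n$, crossing lines $J_1,J_2,\ldots$ into tiles $Q_1,Q_2,\ldots$. Finish by entering the tile on which $H_n$ stops. Let $J_i'$ be the side of $Q_i$ that we meet by following $J_i$ away from $H_n$, on the side of $H_n$ where the walk takes place. We claim, by induction on $n$, that $Q_i$ is reached along $J_i$ or $J_i'$.

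If this holds for $Q_i$ and the walk continues, then $J_i',J_i,H_n,J_{i+1}$ are four consecutive sides of $Q_i$. As $Q_i$ has at least five sides, the chain extends across $J_{i+1}$. So only $i=1$ needs proof. This case is immediate unless $n>1$ and the side $J_1$ of $Q_0$ runs from a vertex $v\in H_{n-1}$ to a vertex $u\in H_n$. If $H_{n-1}$ does not end at $v$, use $(*)$. If it does, then $Q_1$ has a long side with midpoint $v$ and endpoints $u,u'$, and $Q_1$ is the last tile of a walk from $P_{n-2}$ along $H_{n-1}$. That walk is on the side of $u'$. By induction $Q_1$ is reached along $J_1$ or along its other side at $u'$, which is $J_1'$. This proves the claim.

Finally let $P$ be reached along $H$, and let $P'$ share an edge with $P$. If the edge is on a side disjoint from the side $H$, extend the chain. If it is on $H$, or on a consecutive side where $H$ ends, use the claim. Otherwise use $(*)$. The neighbours of $P_0$ are reached, so all tiles are.
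\end{proof}

Write $a_i$ for the label of $H_i$ in a chain. Lemmas \ref{L:banks} and \ref{L:sequence} show that the $a_i$ cross pairwise and that
\begin{equation}\label{E:chain}
D_{a_j}(a_i,a_k)\geq K-2M\qquad(i<j<k).
\end{equation}
This remains true with $a_0$ any label of $P_0$ crossing $a_1$.

\begin{lemma}\label{L:window}
There is $N$, depending on $\Sigma$, such that in any chain, any curve $\delta$ is within distance one of at most $N$ of the $a_i$.
\end{lemma}

\begin{proof}
Suppose $\delta$ is within distance one of $a_i$ and $a_k$, with $i<k$. By \eqref{E:chain} it crosses none of $a_i,\ldots,a_k$, and so is adjacent to all of them. Consider the tiles $P_j$, $i\leq j<k$. Call $P_j$ \emph{visible} if $\delta$ labels one of its sides. Pentagonal $P_j$ are visible, because $a_j,a_{j+1}$ have a unique common neighbour. We make two observations about consecutive tiles $P_j,P_{j+1}$, each also valid with the order reversed. In both we use that a curve adjacent to $\delta$ and crossing $a_{j+1}$ must cross every other neighbour of $a_{j+1}$, since there are no quadrilaterals.

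\emph{If a side $J$ of $P_j$ is labelled $\delta$, then the line $J$ touches $P_{j+1}$.} The label of $J$ is adjacent to $a_{j+1}$, so $J$ is a transversal of $H_{j+1}$. Suppose it misses $P_{j+1}$, and let $b,\ldots,\delta$ label the transversals from $P_{j+1}$ to $J$. Lemma \ref{L:sequence} applies to $a_{j+2},b,\ldots,\delta$. So $a_{j+2}$ crosses $\delta$, a contradiction.

\emph{If neither tile is visible, then they share an edge.} Otherwise let $b,\ldots,b'$ label the transversals of $H_{j+1}$ from $P_j$ to $P_{j+1}$. The first and last label sides of these tiles, so they differ from $\delta$. Lemmas \ref{L:banks} and \ref{L:sequence}, applied to $a_j,b,\ldots,b',a_{j+2}$, give $D_b(a_j,a_{j+2})\geq 2M$. This is impossible, since $\delta$ crosses $b$ and is disjoint from $a_j$ and $a_{j+2}$.

If no $P_j$ is visible and there are at least two of them, then by \eqref{H:special} they all lie in one lift of one of the annuli. Its labels form finitely many orbits of a pseudo-Anosov, so boundedly many are adjacent to $\delta$.

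Suppose instead that a side $J$ of some $P_j$ is labelled $\delta$. Then $J$ touches $P_{j+1}$, so either it contains a side of $P_{j+1}$ or it stops on a long side. In the second case $P_{j+1}$ shares edges only with pentagonal tiles, so the next tile in our range is visible. Its line labelled $\delta$ touches $P_{j+1}$, and therefore is $J$. Continuing in both directions, $J$ touches every $P_j$. By \eqref{H:lines} a line touches boundedly many tiles, and each tile has boundedly many labels adjacent to $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:criterion}]
Join two compact tiles by a chain. By \eqref{E:chain}, a geodesic from $a_i$ to $a_k$ passes within distance one of each intermediate $a_j$. Together with Lemma \ref{L:window} this gives
$$d(a_1,a_n)\geq \frac nN-1,\qquad d(a_1,a_n)\geq\sum_{j<n}d(a_j,a_{j+1})-2n.$$
Lines and compact tiles have bounded diameter, and annular tiles have pseudo-Anosov monodromy. So the distance between the two tiles in $\widetilde\Sigma$ is at most linear in $n+\sum d(a_j,a_{j+1})$, and hence in $d(a_1,a_n)$. Thus the orbit map is a quasi-isometric embedding.
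\end{proof}

\section{The five times punctured sphere}\label{S:05}

\subsection{Pentagons and fans.}
We identify a curve with the arc joining the two punctures it encloses, and write $h_a$ for the half twist about $a$. Thus $d_a(x,h_a^mx)=|m|/2+O(1)$. If $\alpha\in\cF_c$, then $h_\alpha$ acts on $\cF_c$ as a primitive parabolic fixing $\alpha$.

A \emph{turn} at $c$ is an embedded path $(b,c,b')$ in $\cC S$. It is \emph{standard} if $b,b'$ are adjacent in $\cF_c$, that is, if the two arcs have one common endpoint and disjoint interiors. It is an \emph{$m$-fan} with pivot $\alpha$ if $(b,c,\alpha)$ is standard and $b'=h_\alpha^mb$. A standard turn is a $1$-fan. A \emph{pentagon} is a $5$-cycle all of whose turns are standard.

Fix $c$. A \emph{spoke} is an arc from an endpoint of $c$ to one of the other three punctures, with interior disjoint from $c$. A spoke $x$ is adjacent to a unique $s\in\cF_c$, and we say that $x$ lies over $s$. The spokes over $s$ are the $x$ for which $(c,s,x)$ is standard, and $\langle h_c\rangle$ permutes them simply transitively.

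The complement of $c\cup x$ is a twice punctured disc. Looking in this disc, we see that the spokes adjacent to $x$ correspond bijectively to the neighbours of $s$ in $\cF_c$. So the graph of spokes covers $\cF_c$, with deck group $\langle h_c\rangle$. An edge $x,y$ over $s,t$ gives the pentagon $(c,s,x,y,t)$. It follows that a path with four vertices and two standard turns lies on a unique pentagon, and that the pentagons through a standard turn at $c$ form one $\langle h_c\rangle$-orbit.

The holonomy of this cover around a Farey triangle is $h_c^{\pm1}$, with sign determined by the orientation. To see this, draw $c$ as a short horizontal segment at the origin, with left end $P$ and right end $Q$. Put the other punctures $E_1,E_2,E_3$ on the unit circle at angles $90^\circ,330^\circ,210^\circ$. The straight segments $PE_1,QE_2,PE_3,QE_1$ form a lift of a triangle, and the first and last differ by a half twist. The stabilizer of $c$ commutes with $h_c$ and is transitive on positively oriented triangles.

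\begin{lemma}\label{L:cycles}
There is $B_0$ such that the following hold.
\begin{enumerate}
\item\label{anyturn} Every turn $(b,c,b')$ lies on an induced cycle whose turns at $b,b'$ are standard and whose remaining turns, apart from that at $c$, are fans.
\item\label{fanturn} An $m$-fan $(b,c,b')$ with pivot $\alpha$ lies on an induced cycle all of whose other turns are standard. The set consisting of $\alpha$ and the vertices of the cycle has projection of diameter at most $|m|/4+B_0$ to the annulus about $c$. Its projection to any proper subsurface other than the annuli about $c$ and $\alpha$ has diameter at most $B_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b=s_0,\ldots,s_r=b'$ be a path in $\cF_c$ that visits $b$ and $b'$ only once. Suppose it lifts to an induced path of spokes $x_0,\ldots,x_r$. Then $(c,b,x_0,\ldots,x_r,b')$ is an induced cycle, with standard turns at $b,x_0,x_r,b'$. If $s_{i+1}=h_{s_i}^ks_{i-1}$, then $x_{i+1}=h_{s_i}^kx_{i-1}$, so the turn at $x_i$ is a $k$-fan with pivot $s_i$. For \eqref{anyturn}, take a geodesic.

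For \eqref{fanturn}, by symmetry let $m>0$, and use coordinates on $\cF_c$ with $\alpha=\infty$, $b=0$, and $b'=m$. If $m=1$, use a pentagon. Otherwise follow the path
$$0,\ \infty,\ 1,\ 2,\ \infty,\ 3,\ 4,\ \infty,\ 5,\ \ldots$$
until it reaches $m$. Any three consecutive terms span a triangle, so the turns of the lift are standard. Between successive visits to $\infty$ the path goes around a triangle, always with the same orientation. So the lifts of $\infty$ are distinct spokes $y_k=h_c^{\epsilon k}y_0$, with $\epsilon=\pm1$ fixed and $0\leq k\leq m/2$. The lift of each integer is next to some $y_k$ on the path, and hence is adjacent to no other. The lifts of consecutive integers are either consecutive on the path or have a common neighbour $y_k$, in which case they are not adjacent. So the lift is induced.

The bound for $c$ follows from the formula for $y_k$. All the curves involved lie in a bounded number of orbits of $\langle h_\alpha,h_c\rangle$, independent of $m$, so they have bounded intersection with $\alpha\cup c$. This gives the last bound, since $\alpha\cup c$ cuts every other subsurface.
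\end{proof}

An $m$-fan has twisting about $|m|/2$ around its pivot, while its cycle has twisting only about $|m|/4$ around $c$. This gain of a factor of two is what allows the construction to close up.

\subsection{Rings.}\label{SS:rings}
Let $Y$ be a labelled tiled annulus with a corner on each boundary circle. Each boundary edge, with the lines through its endpoints, determines a turn. Suppose that through each such turn $(b,a,b')$ we have chosen an induced cycle with standard turns at $b$ and $b'$. We can then surround $Y$ by a \emph{ring} along each boundary circle, consisting of a \emph{side tile} on each edge and a pentagon at each corner.

The labels are assigned equivariantly as follows. Along a boundary line labelled $a$, each side tile receives its cycle, moved by a power of $h_a$. Two consecutive side tiles, separated by a line labelled $b$, must agree on the label that follows $a,b$. The two candidates make standard turns at $b$, so they differ by a power of $h_a$. Hence \emph{one power of $h_a$ can be chosen freely for each boundary line}, and it determines the others. At a corner, four labels are now prescribed. They form a path with two standard turns, which determines the pentagon.

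In the same way we can attach a single side tile along two consecutive edges of a boundary line. It has a long side, and the interior line between the two edges stops there.

\subsection{The pieces.}
Let $w,A,V$ be as in Proposition \ref{P:05}. Choose a closed neighbourhood $V'\subset V$ of $A$ that misses $w^\pm$. There is an edge path from some vertex $v$ to $wv$, as far from $\langle w\rangle o$ as we like, whose vertices have shadows in $V'$.

The subgraph induced on the $\langle w\rangle$-orbit of this path has finite quotient. In the quotient, choose a closed path of positive winding number that minimizes length divided by winding number. The minimum is attained on a simple cycle. Its lift $\Gamma$ is a geodesic of the subgraph, and so is an induced path in $\cC S$. Repeating the construction farther from $\langle w\rangle o$ gives a second path $\Gamma'$, at distance at least two from $\Gamma$. Both are invariant under some $w^n$. They therefore label the sides of a single annular tile with monodromy $w^n$.

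Surround this tile with a ring using Lemma \ref{L:cycles}\eqref{anyturn}, then a ring using Lemma \ref{L:cycles}\eqref{fanturn}, and then five rings of pentagons. Call the result $Y_0$. Up to the action of $\Mod(S)$, its tiles do not depend on the free choices of powers. Fix $B\geq B_0$ bounding the projections to proper subsurfaces of the labels of each of these tiles, and of the set $\Gamma\cup\Gamma'\cup\langle w\rangle o$. Let $L$ be much larger than $B$ and than the constant $L_0$ of Proposition \ref{P:criterion}.

\begin{definition}
A \emph{necklace} is a labelled annulus made of at most twelve pentagons, each glued to its two neighbours along non-consecutive sides, with a corner on each boundary circle and with all twisting in $[L,3L]$.
\end{definition}

Two pentagons meeting along an edge labelled $a$ differ by a power of $h_a$. So there are finitely many isomorphism types of necklaces.

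For each type $\nu$ we build a piece $Y_\nu$. Start with a necklace of type $\nu$, and call the lines through its interior edges \emph{inherited}. Add a ring of pentagons. Each end of an inherited line is now the midpoint of a boundary line with two edges. These two edges together determine an $m$-fan, whose pivot is the label of the inherited line. In the second ring attach the cycle of Lemma \ref{L:cycles}\eqref{fanturn} along each such pair of edges, and use pentagons elsewhere. \emph{Every inherited line now stops at both ends.} Finish with five rings of pentagons.

\begin{lemma}\label{L:weights}
The free powers in $Y_0$ and the $Y_\nu$ can be chosen so that the twisting is at least $L/2$ along inherited lines, and lies in $[L,3L]$ along all other interior lines.
\end{lemma}

\begin{proof}
Every line of a piece has a universally bounded number of edges, and consecutive tiles on a bank share a label crossing the label $a$ of the line. So the labels on a whole bank have projection of diameter $O(B)$ to $a$. The one exception is a bank containing a long side, where the bound is $|m|/4+O(B)$.

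Inherited lines contain no long sides, so their twisting lies between $L-O(B)$ and $3L+O(B)$. In particular, the fans used to stop them have $|m|/2\leq 3L+O(B)$.

Any other interior line was at some stage a boundary line. At that stage we may translate the projection of its outer bank by any power of $h_a$, and tiles added later project within $O(B)$ of those already on their bank. We can therefore make its twisting at least $L$ and at most
$$L+|m|/4+O(B)\leq \tfrac52L+O(B)\leq 3L.\qedhere$$
\end{proof}

\subsection{Reflection.}
Let $Y$ be one of these finitely many pieces, and call its boundary lines \emph{mirrors}. Each mirror has one or two edges, and no two consecutive mirrors both have one. Adding a ring of pentagons replaces each boundary edge by a path with a corner, and each corner by two corners. So after the five rings, each boundary circle has at least ten mirrors. Moreover, if both ends of an interior line lie on one boundary circle, they are separated by at least four corners in each direction. For lines that were interior before the last two rings this follows from the replacement rule. For the others, the two corner pentagons added at their ends supply four corners on one side, and the rest of the ring supplies them on the other.

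Let $W$ be the right-angled Coxeter group with a generator $r_s$ for each mirror $s$, in which $r_s,r_t$ commute exactly when $s,t$ are at cyclic distance one or three on a boundary circle. Since $W$ is residually finite, for any $N$ it has a finite quotient $G$ that maps onto the abelianization of $W$, and in which $r_sr_t$ has order at least $N$ for each non-commuting pair.

Form a closed surface from $Y\times G$ by gluing $Y\times\{g\}$ to $Y\times\{gr_s\}$ along $s$. If $s$ has label $a$, glue the fibers by a fixed power of $h_a$, from the copy in which $r_s$ occurs evenly to the copy in which it occurs oddly. Choose the power so that the twisting is in $[L,3L]$. This gluing fixes the labels of all lines meeting $s$, and the gluing maps of consecutive mirrors commute. So the closed surface is labelled.

Let $s_1,s_2,s_3,s_4$ be consecutive mirrors. The two or three pentagons having an edge on $s_2\cup s_3$ form a strip from $s_1$ to $s_4$, which enters and leaves each pentagon through non-consecutive sides. The strip has a corner on each of its two flanks. Since $r_{s_1}$ and $r_{s_4}$ commute, four copies of the strip close up to a necklace. We call the necklaces obtained in this way \emph{outer}.

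A closed line is made of copies of one line of $Y$, which is either a mirror or a non-inherited interior line. In both cases that line runs between two mirrors whose generators do not commute. So the closed line passes through at least $N$ copies of $Y$. In each of them it crosses the core of an outer necklace: take $s_1$ to be the line itself in the first case, and take $s_2$ to contain one of its ends in the second.

\subsection{The proof.}

\begin{proof}[Proof of Proposition \ref{P:05}]
Take a disjoint union of the closed surfaces just built, with multiplicities chosen so that each piece occurs the same number $q$ of times. Below, $C$ denotes a constant depending on the pieces but not on $N$ or $q$.

\step{Choosing necklaces.} There are at most $Cq/N$ closed lines, and each crosses at least $N/4$ outer necklaces. Form a graph whose vertices are the pairs consisting of a closed line and an outer necklace that it crosses. Join two pairs if their necklaces meet. This graph has degree at most $C$. Haxell's theorem states that if the vertices of a graph of maximum degree $\Delta$ are partitioned into classes of size at least $2\Delta$, then some independent set meets every class \cite{Haxell}. So for large $N$ there is a family of at most $q$ pairwise disjoint outer necklaces such that each closed line crosses one of them.

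\step{Stopping the closed lines.} Pair each chosen necklace, of type $\nu$ say, with the central necklace of its own copy of $Y_\nu$. Cut along the cores of the two necklaces and reglue crosswise, using an isomorphism between them. The result is again a closed labelled tiled surface, and tiles that are not pentagonal are unaffected.

A line crossing a new seam continues into half of an inherited line, and so it stops. A line crossing no seam was not closed to begin with. Hence \eqref{H:lines} of Proposition \ref{P:criterion} holds. Condition \eqref{H:twist} follows from Lemma \ref{L:weights} and the choice of gluing maps. Before regluing, all long sides on a line were on the same bank. Regluing only replaces ends of lines by parts of inherited lines, which contain no long sides. So \eqref{H:bound} holds. Finally, the tiles with long sides share edges only with pentagons, and all other non-pentagonal tiles lie in copies of the annulus formed by the annular tile and its first two rings. This is \eqref{H:special}.

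Let $\Sigma$ be a component containing an annular tile, or its orientation double cover if it is not orientable. By Proposition \ref{P:criterion} its monodromy is convex cocompact, and the image contains $w^n$.

\step{The limit set.} Let $P_0\subset\widetilde\Sigma$ be the strip labelled by $\Gamma\cup\Gamma'$. Join it to any other tile by a chain, with labels $a_1,\ldots,a_r$. For some $k$, the shadow of $w^{-k}a_1$ lies in $V'$. If $r>1$, then \eqref{E:chain} and the choice of $B$ give $D_{a_1}(w^ko,a_r)\geq 2M$. So in all cases $w^{-k}a_r$ lies in that shadow. Thus every tile has a label in $\langle w\rangle V'$. The limit set lies in the closure of this set, which is contained in $\{w^\pm\}\cup\langle w\rangle V$.
\end{proof}

\section{The higher complexity cases}\label{S:higher}

We return to general $S$ and prove Proposition \ref{P:higher}.

\subsection{Attaching bands.}
A \emph{partial pseudo-Anosov} is a reducible mapping class $k$ that restricts to the identity or to a pseudo-Anosov on each complementary component of its reducing system, with at least one component of the second kind. We call the latter components its \emph{domains}. Let $I(k)$ be the set of curves that cut no domain. It contains the boundary curves of the domains, and has diameter at most two.

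For a marking $x$, the distance $d_Z(x,k^Nx)$ grows linearly if $Z$ is a domain \cite{MMI}. For all other non-annular $Z$ it is bounded independently of $Z$ and $N$. Indeed such a $Z$ is cut by the reducing system, or lies in an identity component, or is a proper subsurface of a domain.

Let $T,\rho$ be as in Theorem \ref{T:main}, with image $F$. For each boundary monodromy $w$, suppose we are given partial pseudo-Anosovs $(k_j)_{j\in\bZ}$ with $k_{j+n}=wk_jw^{-1}$, for some $n\geq2$. Join that boundary component to its copy in a mirror image of $T$ by $n$ parallel bands, gluing fibers across the $j$th band by $k_j^N$. Doing this for all boundary components gives an orientable surface $T_N\supset T$ and an extension $\rho_N$ of $\rho$. The new boundary monodromies are conjugate to the elements $k_j^Nk_{j+1}^{-N}$. By equivariance, each band attached to $\widetilde T$ carries an $F$-conjugate of some $k_j$.

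\begin{lemma}\label{L:bands}
If the sets $I(k)$ of the bands attached to $\widetilde T$ are pairwise disjoint, then $\rho_N$ is convex cocompact for all large $N$.
\end{lemma}

\begin{proof}
The group $\pi_1T_N$ acts on the tree whose edges are the lifted bands. Fix a marking $x$. Each vertex $v$ carries a translate $\cO_v$ of $Fx$, and each edge carries a conjugate of some $k_j$, with its domains. There is $B$, independent of $N$, with the following properties, for all non-annular proper subsurfaces $Z$.
\begin{itemize}
\item The set $\cO_v$, together with the boundaries of the domains of the edges at $v$, has projection of diameter at most $B$ to $Z$.
\item For an edge $vv'$, we have $d_Z(\cO_v,\cO_{v'})\geq N/B-B$ if $Z$ is one of its domains, and $d_Z(\cO_v,\cO_{v'})\leq B$ otherwise.
\end{itemize}

Consider a geodesic in the tree, with edges $e_1,\ldots,e_r$ and vertex sets $\cO_0,\ldots,\cO_r$. We claim that for large $N$, each domain $Z$ of $e_j$ has
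\begin{equation}\label{E:bands}
d_Z(\cO_j,\cO_r)\leq C:=3B+2M.
\end{equation}
We use downward induction on $j$, the case $j=r$ being clear. By hypothesis, each component of $\partial Z$ cuts a domain of $e_{j+1}$. Let $Z'$ be such a domain. In particular $Z$ is not a domain of $e_{j+1}$, so $d_Z(\cO_j,\cO_{j+1})\leq B$. Now $d_{Z'}(\partial Z,\cO_{j+1})$ is large, while $d_{Z'}(\cO_{j+1},\cO_r)\leq C$ by induction. So \eqref{E:behind} gives the claim. Symmetrically, $d_Z(\cO_0,\cO_{j-1})\leq C$.

It follows that different $e_j$ have no domain in common, and that $d_Z(\cO_i,\cO_l)$ is large for each domain $Z$ of $e_j$ whenever $i<j\leq l$.

Suppose the geodesic runs from the base vertex to its image under $g\in\pi_1T_N$. By Theorem \ref{T:proj}\eqref{count}, $r$ is at most linear in the word length of $\rho_N(g)$. Let $c_j$ be a boundary curve of a domain of $e_j$, and set $c_0=o$ and $c_{r+1}=\rho_N(g)o$. By Theorem \ref{T:proj}\eqref{BGI},
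$$\sum_{j=0}^r d(c_j,c_{j+1})\leq d(c_0,c_{r+1})+O(r).$$
As $F$ is convex cocompact, the word length of $g$ is at most linear in $r$ plus this sum. Hence $\rho_N$ is injective with undistorted image.

Non-trivial elements fixing a vertex of the tree are pseudo-Anosov. Suppose that $g$ has an axis and that $\rho_N(g)$ fixes a curve $\delta$. Then $\delta$ cuts a domain $Z$ of one of any two consecutive edges of the axis. By \eqref{E:bands}, $d_Z(\delta,\cO_v)$ is large for all $v$ on one side of this edge. After possibly inverting $g$, the distinct subsurfaces $Z_m=\rho_N(g)^{-m}Z$ therefore satisfy $d_{Z_m}(\delta,x)>M$ for all large $m$. This contradicts Theorem \ref{T:proj}\eqref{count}. So the image is purely pseudo-Anosov, and \cite{BBKL} applies.
\end{proof}

\subsection{Circuits of involutions.}
For each non-exceptional $R=S_{g,p}$ other than $S_{0,5}$, fix an involution $\sigma$ whose quotient has genus zero and which fixes at most one puncture. The quotient has $2g+2$ \emph{branch points}, counting the image of a fixed puncture, and $\lfloor p/2\rfloor$ \emph{ordinary} punctures. Their total number is at least five, and is less than $p$ if $g=0$. So repeatedly taking such quotients leads to $S_{0,5}$.

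\begin{definition}
A \emph{circuit} is a cyclic sequence of at least three involutions of $R$, of the same topological type as $\sigma$, together with a partial pseudo-Anosov commuting with each consecutive pair. We require the sets $I(k)$ of these partial pseudo-Anosovs to be finite and pairwise disjoint.
\end{definition}

\begin{lemma}\label{L:circuits}
The pure mapping class group $\PMod(R)$ has a finite generating set in which each element $t$ either commutes with $\sigma$, or is such that $\sigma$ and $t\sigma t^{-1}$ are consecutive in a circuit.
\end{lemma}

\begin{proof}
We first describe the main source of circuits, and then list generators.

\step{Circuits from the lantern relation.} Call a set of punctures of $R/\sigma$ \emph{even} if it is non-empty and contains an even number of branch points. Suppose $c$ lies over a curve each of whose sides can be divided into two even sets. Then $c$ is essential in a four-holed sphere $Y$ that embeds in the quotient and is disjoint from $\sigma Y$.

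For each essential curve $a$ of $Y$, there is a partial pseudo-Anosov $k_a$ commuting with $\sigma$ and $\tau_a$, with $I(k_a)=\{a,\sigma a\}$. To get it, lift a power of a mapping class that is pseudo-Anosov on each side of the image of $a$ other than a pants. A side that is a pants contains two ordinary punctures, and so lifts to two pants. For $t$ supported in $Y$, the element $tk_at^{-1}$ commutes with the conjugates of $\sigma$ by $t$ and by $t\tau_a$, and its set $I$ is $\{ta,\sigma a\}$.

Choose a lantern relation $\tau_c\tau_d\tau_e=z$, where $z$ is the boundary multitwist of $Y$. The conjugates of $\sigma$ by $1,\tau_c,\tau_c\tau_d,z$ are joined by three steps, whose sets $I$ are
$$\{c,\sigma c\},\qquad\{\tau_cd,\sigma d\},\qquad\{e,\sigma e\}.$$
These are pairwise disjoint. Conjugating the relation by a high power of a pseudo-Anosov on $Y$ gives a second factorization of $z$, involving six new curves. The two together give a circuit of length six, in which $\sigma$ and $\tau_c\sigma\tau_c^{-1}$ are consecutive.

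\step{Case 1: $g=0$.} Put the punctures at the vertices of a regular polygon with an even number of sides, together with $\infty$ if $p$ is odd, and let $\sigma$ be the half-turn. The twists about the straight chords generate $\PMod(R)$. Diameters are invariant. Any other chord joins two ordinary punctures in the quotient, leaving two branch points and at least one ordinary puncture on the other side. So the construction above applies.

\step{Case 2: $g\geq1$.} Join the branch points by a chain of arcs, starting at the image of the fixed puncture if there is one. Choose nested discs $E_0\subset\cdots\subset E_{\lfloor p/2\rfloor}$ about the first arc, where $E_j$ contains $j$ ordinary punctures and $\partial E_j$ meets the chain once. If $g\geq2$, let $E$ be a regular neighbourhood of the last disc together with the first three arcs. The curves lying over the arcs other than the first, over the $\partial E_j$, and over $\partial E$ include the standard twist generators of $\PMod(R)$ \cite[Corollary 2.11]{LP}. Each of these curves is invariant or is covered by the construction above, except for a curve $c$ over $\partial E_0$ when $p$ is odd.

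In that case let $R'$ be obtained by filling in the fixed puncture. The Birman exact sequence identifies the mapping classes of $R$ fixing this puncture with the lifts to $\bH^2$ of mapping classes of $R'$. The half-turn about any point of $\bH^2$ over a branch point becomes an involution of $R$ of the same type as $\sigma$, and $\sigma$ itself is the half-turn about a point $x$. Now $\tau_c\sigma\tau_c^{-1}=\tau_c\tau_{\sigma c}^{-1}\sigma$ is the product of a point push and $\sigma$. It is therefore the half-turn about the other end $y$ of a lift of the first arc starting at $x$.

Complete the first arc to a triangle with third vertex a branch point and no punctures inside, and lift it to a triangle with side $xy$. For each side, take a mapping class of $R/\sigma$ that fixes the side and is pseudo-Anosov on its complement. Lift a power of it so as to fix the lifted side. The result commutes with the half-turns at both ends. Its set $I$ consists of two curves, both isotopic in $R'$ to the preimage of that side. The three sets are thus disjoint, and we have a circuit of length three.
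\end{proof}

\begin{lemma}\label{L:path}
Suppose $\sigma$ does not commute with all of $\PMod(R)$. Let $w\in\PMod(R)$ be pseudo-Anosov, and let $V$ be a neighbourhood of a path in $\partial\cC R-\{w^\pm\}$ from a point to its image under $w$. Then there are $n\geq2$, involutions $\sigma_j$ of the same type as $\sigma$, and partial pseudo-Anosovs $k_j$, for $j\in\bZ$, such that:
\begin{enumerate}
\item conjugation by $w$ shifts both sequences by $n$;
\item $k_j$ commutes with $\sigma_{j-1}$ and $\sigma_j$;
\item the sets $I(k_j)$ are pairwise disjoint, and lie in $V$ for $1\leq j\leq n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the generators of Lemma \ref{L:circuits} and their inverses, fixing a circuit for each one that does not commute with $\sigma$. The group $\PMod(R)$ acts on $\cC R$ with finitely many orbits of edges and with finitely generated vertex stabilizers. So any edge path is followed, within uniformly bounded distance, by the orbit of a path in the Cayley graph. We can thus find a path $g_0,\ldots,g_r=wg_0$ in the Cayley graph with all the $g_io$ as close to the given boundary path as we like. By inserting a backtrack, we assume that some step uses a generator not commuting with $\sigma$.

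Consecutive involutions $g_i\sigma g_i^{-1}$ are equal or are consecutive in a translate of one of the fixed circuits. In the second case let $k$ be the partial pseudo-Anosov between them, and replace this step by the rest of the circuit, conjugated by $k^m$. This leaves the two involutions unchanged. The new sets $I$ lie within a distance $D$ of $g_io$ that is independent of $m$ and of the path. We may therefore assume that they lie in $V$. We may also assume that each non-trivial power of $w$ moves each $g_io$ by more than $2D$, since $g_io$ is far from $\langle w\rangle o$.

Each curve in the sets $I$ of the rest of the circuit lies outside $I(k)$, so it has an infinite orbit under $k$. Only finitely many $\langle w\rangle$-translates of previously chosen curves are within distance $D$ of $g_io$. So we can choose the exponents $m$ one at a time to avoid all such translates. Now extend periodically.
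\end{proof}

\subsection{The proof.}

\begin{proof}[Proof of Proposition \ref{P:higher}]
We begin with a preliminary application of Lemma \ref{L:bands}. The group $F=\rho(\pi_1T)$ acts freely on curves, with infinitely many orbits. For each boundary component choose two curves, all in distinct orbits, and for each chosen curve $a$ a partial pseudo-Anosov with $I(k)=\{a\}$. Attach the corresponding bands. For $N$ large and sufficiently divisible, all the new boundary monodromies lie in $\PMod(S)$. Set $R=S$, unless $S\neq S_{0,5}$ and its involution $\sigma$ commutes with all of $\PMod(S)$. In that case set $R=S/\sigma$, and take $N$ so divisible that the boundary monodromies descend to $\PMod(R)$. This exception does not arise for spheres.

Suppose now that we have a convex cocompact extension, whose image we again call $F$, and that each boundary monodromy $w_i$ descends along some tower to an element of $\PMod(R)$, where $R\neq S_{0,5}$. Take $A_i,V_i$ from Lemma \ref{L:arcs}, and apply Lemma \ref{L:path} to each $w_i$ on $R$. Replace the resulting $k_j$ by powers that lift to partial pseudo-Anosovs of $S$, and choose the lifts $\tilde k_j$ equivariantly under $w_i$.

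We check the hypothesis of Lemma \ref{L:bands}. Disjointness of $I(k_j)$ and $I(k_l)$ says that the domains of $k_j$ and $k_l$ together fill $R$. Their preimages then fill $S$, so the sets $I(\tilde k_j)$ along one boundary line are disjoint. If the neighbourhoods used in Lemma \ref{L:path} are small enough, these sets lie in $\langle w_i\rangle V_i$. So the sets for different boundary lines are disjoint by Lemma \ref{L:arcs}.

We obtain a convex cocompact extension with boundary monodromies $\tilde k_j^N\tilde k_{j+1}^{-N}$. Both $k_j$ and $k_{j+1}$ commute with $\sigma_j$. So for sufficiently divisible $N$, this monodromy descends one step further, to $\PMod(R/\sigma_j)$. After finitely many repetitions we reach $S_{0,5}$, and we let $T'$ be the resulting surface.

Finally, consider the bands attached in the last application of Lemma \ref{L:bands}. Counting signed passages through each band modulo $n$ gives a homomorphism from $\pi_1T'$ to a product of copies of $\bZ/n$. It is trivial on $\pi_1T$. Each boundary component of $T'$ passes once through each of two distinct bands, so its image has order exactly $n$. The kernel defines the cover required in \eqref{cover}.
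\end{proof}

\end{document}
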